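# The Levi-flat Plateau problem for real-analytic boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M\subset\mathbb C^N$, $N\ge3$, be a compact real-analytic submanifold of real codimension two whose complex points are nondegenerate. We prove that $M$ bounds a compact immersed real-analytic Levi-flat hypersurface with finitely many singular points if and only if $M$ is nowhere minimal. No convexity, ellipticity or topological hypothesis is needed, and the CR orbits may be dense. For arbitrary complex points we construct the filling outside a pluripolar set. We also prove that a nowhere minimal real-analytic submanifold can be holomorphically flattened at every complex point of rank at least two. This settles the case left open by Fang and Huang.

## 1. Introduction

Throughout, $M\subset\mathbb C^N$, $N\geq 3$, is a real-analytic submanifold of real codimension two. A point $p\in M$ is a *complex point* if $T_pM$ is a complex hyperplane, and a *CR point* otherwise. We call $M$ *nowhere minimal* if the local CR orbit of every CR point has positive codimension in $M$.

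Near a complex point, $M$ is a graph $w=F(z,\bar z)=O(|z|^2)$ over $z\in\mathbb C^{N-1}$. The *rank* of the point is the rank of the matrix $(F_{z_j\bar z_k}(0))$. The point is *nondegenerate* if its rank is $N-1$.

We say that $M$ is *flat* at $p$ if some holomorphic function $f$ near $p$, with $df(p)\ne0$, is real on $M$.

The Levi-flat Plateau problem asks which compact $M$ bound a Levi-flat hypersurface. Nowhere minimality is necessary. The question is whether it is sufficient.

### Previous results

Lebl [L1] solved the local real-analytic problem at CR points. In [L2] he proved analyticity and uniqueness results for a smooth global solution, assuming that one exists. Existence was known in the following cases.

* Dolbeault, Tomassini and Zaitsev [DTZ] treated smooth connected $M$ with at least one complex point, all complex points elliptic, and no complex submanifolds of dimension $N-2$. Such an $M$ is a sphere, and they obtain a possibly singular filling.
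* Dolbeault [Do] allowed certain special hyperbolic points, and left general hyperbolic points open.
* Lebl, Noell and Ravisankar [LNR1] treated real-analytic CR images of boundaries of domains in $\mathbb C^{N-1}\times\mathbb R$, with nondegenerate complex points.
* Fang, Huang, Yin and Zhou [FHYZ] obtained a nonsingular filling when $M$ has exactly two complex points, both elliptic, and lies in the boundary of a strongly pseudoconvex domain.

In all these cases the CR orbits lie in compact level sets of a global function, and these level sets are filled one at a time. In general no such function exists (Example 1 in §7).

At complex points, Huang and Yin [HY] and then Fang and Huang [FH] proved that a nowhere minimal $M$ is flat at every nondegenerate point outside the family
$$w=|z_1|^2-|z_2|^2+\lambda(z_1^2+\bar z_1^2+z_2^2+\bar z_2^2)+O(|z|^3),\qquad \lambda\ge\tfrac12 .$$
This family and the degenerate points remained open; see [LNR2] and the survey [GS].

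### New results

Solutions can intersect themselves [DTZ], so we work with immersions. "Discrete" always means closed and discrete.

**Definition.** Let $M$ be compact, and let $E\subset\mathbb C^N$ be a compact pluripolar set, possibly empty. A *filling of $M$ off $E$* is a locally compact Hausdorff space $H$ with a proper continuous map $\iota:H\to\mathbb C^N\setminus E$ with bounded image, such that:

1. outside a discrete nowhere dense set of *singular points*, $H$ is a real-analytic $(2N-1)$-manifold with boundary, and $\iota$ is a Levi-flat immersion, real-analytic up to the boundary;
2. $\iota$ maps $\partial H$ diffeomorphically onto $M\setminus E$;
3. no sheet is repeated, that is, distinct nonsingular points determine distinct germs of real-analytic hypersurfaces.

A singular point is *standard* if near it $\iota$ is a homeomorphism onto $\{\operatorname{Im}f=0\}$, where $f$ is holomorphic with an isolated critical point.

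**Theorem A.** *Let $M\subset\mathbb C^N$, $N\ge3$, be any compact real-analytic submanifold of real codimension two.*

1. *$M$ has a filling off some compact pluripolar set if and only if $M$ is nowhere minimal. Any two fillings agree outside a compact pluripolar set.*
2. *Suppose that $M$ is nowhere minimal, and let $S$ be the compact set of points where $M$ is not flat. Then $S$ consists of complex points of rank at most one, its polynomial hull $\widehat S$ is pluripolar, and $M$ has a filling $H$ off $\widehat S$.*
3. *If $N\geq4$, all singular points of $H$ are standard. If $N=3$, a singular point is standard whenever $H$ contains a germ of a complex surface through it.*

When $S$ is empty, $H$ is compact. This gives the following.

**Corollary.** *Suppose that $M$ is compact and all its complex points have rank at least two; for example, they are nondegenerate. Then $M$ is nowhere minimal if and only if it is the boundary of a compact immersed Levi-flat hypersurface with finitely many interior singular points, real-analytic up to the whole boundary.*

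The local ingredient is the next theorem.

**Theorem B.** *A nowhere minimal real-analytic submanifold of codimension two in $\mathbb C^N$, $N\ge3$, is flat at every complex point of rank at least two.*

The rank bound is sharp, by [FH, Example 3.1]. The examples in §7 show that singular points occur and that $\widehat S$ cannot be omitted.

Our method uses real-analyticity, so it does not replace the results of [DTZ, FHYZ] for smooth boundaries. We prove no volume bound near $\widehat S$, or near a nonstandard singular point in $\mathbb C^3$. We do not know whether nonstandard points exist. Excluding them would prove the conjecture that $\mathbb{CP}^2$ contains no compact nonsingular real-analytic Levi-flat hypersurface (Example 4).

### Method

We continue the foliation of $M$ by CR orbits to a singular holomorphic foliation of a Stein manifold. The idea of using such a continuation comes from Lins Neto's work on projective Levi-flats [LN].

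Local fillings then differ by objects that are locally constant along the leaves. The leaves have complex dimension at least two, so a Hartogs-type sweeping argument in the tradition of Rothstein and Andreotti–Grauert applies, whatever their dynamics. A plurisubharmonic weight keeps the sweep away from the singularities of the foliation. Finally we show that the filling meets those singularities only in a discrete set.

## 2. Proof of Theorem B

Put $n=N-1$ and write $M$ as $w=F(z,\bar z)$. We work with germs at $0\in\mathbb C^n_z\times\mathbb C^n_\zeta$. Set
$$g^*(z,\zeta)=\overline{g(\bar\zeta,\bar z)},\qquad G=F^*,\qquad \Phi(z,\zeta)=(z,F(z,\zeta)).$$
Replacing $w$ by $w-F(z,0)$, we may assume $F(z,0)=0$. Then
$$F=z^TA\zeta+\tfrac12\zeta^TB\zeta+O(3),\qquad G=z^TP\zeta+\tfrac12z^T\bar Bz+O(3),$$
where $B$ is symmetric and $P=\bar A^T$.

Since $\operatorname{rank}A\ge2$, the polynomial $\det(R^TAR')$ in the $n\times2$ matrices $R,R'$ is nonzero. It stays nonzero on $R'=\bar R$. So after a linear change of $z$, the upper left $2\times2$ block of $A$ is invertible. In particular,
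$$\{F_{\zeta_1}=F_{\zeta_2}=0\}\ \text{ and }\ \{G_{z_1}=G_{z_2}=0\}\quad\text{have codimension two.}\tag{1}$$

The complexified CR vector fields and their conjugates are
$$V_{jk}=F_{\zeta_k}\partial_{\zeta_j}-F_{\zeta_j}\partial_{\zeta_k},\qquad U_{jk}=G_{z_k}\partial_{z_j}-G_{z_j}\partial_{z_k}.$$

**Step 1: descent.** *A meromorphic germ $g$ annihilated by all $V_{jk}$ equals $h\circ\Phi$ for a meromorphic germ $h$. If $g$ is holomorphic, so is $h$.* (The holomorphic case is contained in [LNR2].)

Write $z=(z',z'')$ with $z'=(z_1,z_2)$. For small $r>0$, the map $\Phi$ is a submersion along the sphere $\{|z'|=r,\ z''=0,\ \zeta=0\}$. Near each point of this sphere, $g=h\circ\Phi$ for a unique germ $h$. These germs define a meromorphic function near $\{|z'|=r,\ z''=0,\ w=0\}$.

By the Hartogs–Levi extension theorem, $h$ extends to a neighbourhood of $\{|z'|\le r,\ z''=0,\ w=0\}$. The extension is holomorphic if $g$ is. The identity principle gives $g=h\circ\Phi$ near $0$.

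**Step 2: the orbit foliation.** Let $U=U_{12}$ and $V=V_{12}$, with components $U^j$ and $V^k$, and put
$$L=\sum G_{z_j\zeta_k}U^jV^k .$$
We claim that $L$ has order exactly two. Its order is at least two. On $z''=\zeta''=0$, with $A,B,P$ denoting the $2\times2$ blocks, its quadratic part is
$$\det P\cdot(\zeta+P^{-1}\bar Bz)^T(A^Tz+B\zeta).$$
If the block $B$ is nonzero, so is the pure $\zeta$-part $\det P\cdot\zeta^TB\zeta$. Otherwise the expression equals $\det P\cdot z^TA\zeta\not\equiv0$. This proves the claim.

Over the field of meromorphic germs, the annihilator of all $U_{jk},V_{jk}$ is spanned by
$$\partial_\zeta F=\sum F_{\zeta_j}d\zeta_j\quad\text{and}\quad\partial_zG=\sum G_{z_j}dz_j .$$
Moreover $d(\partial_\zeta F)(U,V)=L^*$ and $d(\partial_zG)(U,V)=-L$.

The Lie algebra generated by these vector fields therefore has generic rank at least $2n-1$. By nowhere minimality its rank is less than $2n$ on $\{\zeta=\bar z\}$, hence everywhere. Its annihilator is thus spanned by one integrable form
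$$\theta=\alpha\,\partial_\zeta F+\beta\,\partial_zG,$$
where $\alpha,\beta$ are coprime holomorphic germs.

The equation $d\theta(U,V)=0$ reads $\alpha L^*=\beta L$. Hence $\alpha$ and $\beta$ are nonzero, and
$$\alpha\ \text{ divides }\ L.\tag{2}$$
The annihilator is invariant under $*$, so $\beta$ is a unit times $\alpha^*$.

Write $\theta/\alpha=dF+\sum g_j\,dz_j$. By integrability, its Lie derivative along $V_{kl}$ is a multiple of $\theta$. This derivative is $\sum_j(V_{kl}g_j)\,dz_j$, which has no $d\zeta$-part, so it vanishes. By Step 1, $\theta/\alpha$ is a pull-back under $\Phi$.

Clearing denominators gives an integrable holomorphic form
$$\omega=a\,dw+\sum b_j\,dz_j$$
whose zero set has codimension at least two. By (1), the zero sets of $\Phi^*\omega$ and $\theta$ also have codimension at least two. These proportional forms therefore differ by a unit, and we may assume that they are equal:
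$$\alpha=a(z,F),\qquad \beta G_{z_j}=\alpha F_{z_j}+b_j(z,F).\tag{3}$$
In particular, $b_j(0)=0$.

**Step 3: $\alpha$ is a unit.** By (2), the order of $\alpha$ is at most two.

Suppose that it is one. By (3), the linear part of $\alpha$ depends only on $z$. So the linear part of $\beta$ is a nonzero form $m(\zeta)$. Put $z=0$ in (3) and compare quadratic terms. This gives
$$m(\zeta)\,(P\zeta)_j=c_j\,\zeta^TB\zeta,\qquad j=1,2,$$
with constants $c_j$. The two left sides are linearly independent, a contradiction.

Suppose that the order is two. Then $\alpha$ is a unit times $L$, so it vanishes on $\{G_{z_1}=G_{z_2}=0\}$. By the implicit function theorem, this set contains a graph $\zeta=\sigma(z)$ through $0$. By (3), the functions $a,b_1,b_2$ vanish on the hypersurface $w=F(z,\sigma(z))$.

The preimage of this hypersurface under $\Phi$ is a hypersurface through $0$. On it, (3) gives $\alpha=\beta G_{z_1}=\beta G_{z_2}=0$. By (1), $\beta$ vanishes on it too. This contradicts coprimality.

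**Step 4: a real first integral.** Now $\omega(0)\ne0$. By Frobenius, $\omega$ has a holomorphic first integral $f$ with $df(0)\ne0$.

The function $f\circ\Phi$ is annihilated by all $U_{jk}$, so $(f\circ\Phi)^*$ is annihilated by all $V_{jk}$. Step 1 gives a holomorphic germ $h$ with $h=\bar f$ on $M$. Both $f+h$ and $i(f-h)$ are real on $M$, and at least one of them has nonzero differential at $0$. ∎

## 3. Uniqueness, and the Stein manifold attached to $M$

From now on $M$ is compact. By Diederich–Fornæss [DF], a compact real-analytic subset of $\mathbb C^N$ contains no germ of a complex curve. In particular, CR points are dense in $M$.

We repeatedly use the maximum principle: a strictly plurisubharmonic (psh) function has no local maximum on a positive-dimensional complex analytic germ.

### Necessity

Suppose that $M$ has a filling off $E$. A real-analytic Levi-flat hypersurface is locally of the form $\{\operatorname{Im}f=0\}$ with $df\ne0$. So $M$ is flat at the points of $M\setminus E$, and is nonminimal at the CR points among them.

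Generic real-analytic submanifolds are not pluripolar, so these points are dense in $M$. Minimality is an open condition in the real-analytic category [BER]. Hence $M$ is nowhere minimal.

Assume from now on that $M$ is nowhere minimal.

**Lemma 3.1.** *The set $S$ consists of complex points of rank at most one, and $\widehat S$ is pluripolar. At each point of $M\setminus S$ there is exactly one germ of a nonsingular real-analytic Levi-flat hypersurface containing $M$.*

*Proof.* At CR points we follow [L1, L2]. An orbit of codimension two in $M$ would be a complex manifold of dimension $N-2\geq1$, which is excluded. So all orbits have codimension one, and they form a real-analytic foliation. A local real submersive first integral is a real-analytic CR function, and therefore extends holomorphically. Thus $M$ is flat at CR points. Theorem B now gives the first assertion.

The set of complex points is real-analytic, so it is a countable union of real-analytic CR submanifolds. None of these is generic, so each lies locally in a complex hypersurface [BER]. By Josefson's theorem that locally pluripolar sets are pluripolar [J], some psh function $v\not\equiv-\infty$ on $\mathbb C^N$ equals $-\infty$ on $S$. Polynomial and psh hulls coincide, so $v=-\infty$ on $\widehat S$.

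Finally, let $f$ and $g$ both flatten $M$ at $p$. They are constant on the orbits, so $df\wedge dg=0$ at nearby CR points of $M$. Since $M$ is generic there, $df\wedge dg\equiv0$. Thus $g=h\circ f$ for a biholomorphic germ $h$. This germ is real on a real interval, since $f|_M$ is nonconstant. So $f$ and $g$ define the same Levi-flat germ. ∎

### Uniqueness

Let $\mathcal G$ be the set of all germs, at all points of $\mathbb C^N$, of nonsingular real-analytic Levi-flat hypersurfaces. The germs of any one hypersurface form a chart. This makes $\mathcal G$ a real-analytic $(2N-1)$-manifold, not second countable, immersed in $\mathbb C^N$. It is Hausdorff by the identity principle.

By Lemma 3.1, $M\setminus S$ lifts to a real-analytic hypersurface $\widetilde M\subset\mathcal G$. The lift is closed over $\mathbb C^N\setminus S$.

Given two fillings, let $E$ be the union of their exceptional sets and the images of their singular points. This is a compact pluripolar set. Over $\mathbb C^N\setminus E$, each filling is identified with a closed region of $\mathcal G$ with boundary $\widetilde M$.

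Both characteristic functions jump across $\widetilde M$, so their sum modulo two extends to a locally constant function. Its support projects onto a bounded closed subset $W$ of $\mathbb C^N\setminus E$, which contains a Levi-flat germ through each of its points.

Take a psh function $v\not\equiv-\infty$ equal to $-\infty$ on $E$. If $W\neq\emptyset$, then $W$ is not pluripolar, so $v+|z|^2$ attains a finite maximum over $\overline W$ at a point of $W$. This contradicts the maximum principle on the leaf through that point. So the fillings agree off $E$.

### The manifold $X$

By a *foliation* we mean a singular holomorphic foliation of codimension one. It is given locally, up to a unit, by an integrable holomorphic $1$-form whose zero set has codimension at least two. Germs of foliations on $\mathbb C^N$ form a Hausdorff étalé space.

A Levi-flat germ $\{\operatorname{Im}f=0\}$ determines the foliation germ $df=0$. So $M\setminus S$ lifts to this étalé space, and we identify it with its lift. Let $X$ be the union of the components that meet the lift. It comes with a local biholomorphism $\pi:X\to\mathbb C^N$ and a tautological foliation $\mathcal F$. The singular set $Z$ of $\mathcal F$ is disjoint from the lift.

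**Lemma 3.2.** *$X$ is Stein.*

*Proof.* There are at most countably many components, so it suffices to treat one, $X_0$. After reordering the coordinates, $\mathcal F$ is given on $X_0$ by $dz_N+\sum_{j<N}g_j\,dz_j$ with meromorphic $g_j$.

Meromorphic functions on a Riemann domain extend to its envelope of holomorphy [KS], and the envelope $X_1$ is Stein by Oka's theorem. Integrability persists, so $\mathcal F$ extends to $X_1$. Taking germs gives a map $X_1\to X_0$ over $\mathbb C^N$. By the identity principle it is inverse to the canonical map $X_0\to X_1$. ∎

Choose a smooth psh exhaustion $\rho\geq0$ of $\mathbb C^N$ that vanishes exactly on $\widehat S$ and is strictly psh elsewhere [St, Theorem 1.3.8]. If $S=\emptyset$, take $\rho=1+|z|^2$. We also write $\rho$ for $\rho\circ\pi$, and put
$$X'=\{\rho>0\}\subset X,\qquad \Omega=X'\setminus Z .$$

## 4. A Hartogs theorem along the leaves

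Let $\mathcal H\subset\mathcal G$ be the open set of Levi-flat germs whose foliation germ belongs to $\Omega$. Let $e:\mathcal H\to\Omega$ be the resulting immersion. In a flow box with transverse coordinate $\tau\in\mathbb C$, the points of $\mathcal H$ are the germs of the hypersurfaces $\tau^{-1}(\gamma)$, where $\gamma$ is a nonsingular real-analytic arc.

Let $V\subset\Omega$ be open.

* A *solution* on $V$ is a closed codimension-zero submanifold $T\subset e^{-1}(V)$ with boundary $\widetilde M\cap e^{-1}(V)$, such that $e:T\to V$ is proper.
* A *cycle* on $V$ is an open and closed subset $C\subset e^{-1}(V)$ such that $e:C\to V$ is proper.

The *support* of either is its image under $e$. Both notions are local on $V$, so compatible local solutions glue.

We add these objects by adding their characteristic functions modulo two off $\widetilde M$. The sum of two solutions is a cycle. The sum of a solution and a cycle is a solution.

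Solutions exist locally. Away from $M$, take the empty set. Near a point of $M$, take one side of $M$ in the Levi-flat germ containing it.

By properness, a cycle is given near each point by finitely many hypersurfaces $\tau^{-1}(\gamma_i)$. Hence:

> $(*)$ In a flow box, the germ of a cycle at $(z,\tau)$ is described by a finite set of germs of arcs at $\tau$, and this set is locally independent of $z$.

**Lemma 4.1.** *Let $\varphi$ be a smooth strictly psh exhaustion of $X$, and let $\chi\ge0$ be a smooth psh function on $X$. Let $V\subset\Omega$ be an open set containing the compact set $Q=\operatorname{supp}\chi\cap\{\varphi\le0\}$. Then every solution on $V\cap\{\varphi>0\}$ extends uniquely to a solution on $V\cap(\{\varphi>0\}\cup\{\chi>0\})$.*

*Proof.* For $s\geq0$ put $\varphi_s=\varphi+s\chi$ and $V_s=V\cap\{\varphi_s>0\}$. These sets increase to the required set, and $V_s\setminus V_0\subset Q$.

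*Uniqueness.* Two extensions to $V_s$ differ by a cycle whose support $W$ is closed in $V_s$ and contained in $Q$. The sets $W\cap\{\varphi_s\ge\varepsilon\}$, $\varepsilon>0$, are therefore compact. If $W\neq\emptyset$, then $\varphi_s$ attains a maximum on $W$. This contradicts the maximum principle on a plaque.

The set of $s$ for which the extension to $V_s$ exists is an interval containing $0$. It is closed, by uniqueness and because $V_s=\bigcup_{s'<s}V_{s'}$ for $s>0$. It remains to extend a solution $T$ on $V_s$ to some $V_{s+\varepsilon}$. Put $\Gamma=Q\cap\{\varphi_s=0\}$.

*Local connectedness.* Let $p\in\Gamma$. Take a flow box $U\subset V$ that carries a solution $T_0$, with coordinates $(z,\tau)\in\mathbb C^{N-1}\times\mathbb C$ centred at $p$. Write $v=\varphi_s$. We claim that there are a point $b$ with $v(b,0)>0$ and a neighbourhood $U_p$ of $p$ such that every $(z,\tau)\in U_p\cap V_s$ can be joined to $(b,\tau)$ by a path in $U\cap V_s$ with $\tau$ constant.

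If $d_zv(p)\ne0$, take a short vector $b$ in a direction in which $v$ increases. Move along straight segments from $z$ to $z+b$, and then to $b$.

If $d_zv(p)=0$, let $q$ be the real Hessian of $v(\cdot,0)$ at $0$. We have $q(h)+q(ih)>0$ for $h\neq0$. So a real subspace on which $q\le0$ contains no complex line, and has dimension at most $N-1$. Hence $q$ has at least $N-1\geq2$ positive eigenvalues.

Choose a real $2$-plane $\Pi$ on which $q$ is positive definite. Near $p$, the function $v$ is strictly convex in the directions of $\Pi$. Choose a small circle $O\subset\Pi$ centred at $0$, and a point $b\in O$. Then $v(\cdot,0)>0$ on $O$. So for $(z,\tau)$ close to $p$, the function $v(\cdot,\tau)$ is positive on $z+O$ and on the segment from $z+b$ to $b$.

By convexity, $v(\cdot,\tau)$ is nondecreasing along one of the two segments from $z$ to $z\pm b$. Follow that segment, then follow $z+O$ to $z+b$, and then go straight to $b$. This proves the claim.

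*Local extension.* The sum $T+T_0$ is a cycle on $U\cap V_s$. Near $(b,0)$ it is given by finitely many arcs. After shrinking $U_p$, the same arcs define a cycle $C_p$ on $U_p$. By the claim and $(*)$, we have $C_p=T+T_0$ on $U_p\cap V_s$. Thus $T_p=T_0+C_p$ is a solution on $U_p$ that agrees with $T$ on $U_p\cap V_s$.

*Gluing.* By the maximum principle, the plaque through any $x\in\Gamma$ meets $V_s$ arbitrarily close to $x$. So by $(*)$, all the $T_p$ defined at $x$ have the same germ there.

Cover $\Gamma$ by finitely many open sets $U_p'\Subset U_p$. Let $U'$ be the set of $x\in\bigcup U_p'$ at which all the $T_p$ with $x\in\overline{U_p'}$ have the same germ. This is an open neighbourhood of $\Gamma$, and the $T_p$ extend $T$ to $V_s\cup U'$.

Finally, $V_{s+\varepsilon}\setminus V_s$ lies in $Q\cap\{\varphi_s\le0\le\varphi_{s+\varepsilon}\}$. These compact sets decrease to $\Gamma$ as $\varepsilon\downarrow0$. Hence $V_{s+\varepsilon}\subset V_s\cup U'$ for small $\varepsilon$. ∎

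**Proposition 4.2.** *There is a solution $T$ on $\Omega$ such that $e(T)\cap\{\rho\ge\delta\}$ is relatively compact in $X$ for every $\delta>0$.*

*Proof.* Since $X$ is Stein, $Z$ is the zero set of a holomorphic map $g:X\to\mathbb C^k$. Fix $\delta>0$. The set $M\cap\{\rho\ge\delta\}$ is compact in $X$. Choose a strictly psh exhaustion $\varphi$ that is negative on it, and scale $g$ so that $|g|\le1$ on $\{\varphi\le0\}$.

Let $\kappa$ be a smooth convex nondecreasing function that vanishes exactly on $(-\infty,0]$. Put
$$V=\{\rho>\delta\}\setminus Z,\qquad \chi_\varepsilon=\kappa\big(\rho+\varepsilon\log|g|^2-2\delta\big).$$
The function $\chi_\varepsilon$ is smooth and psh on $X$, and vanishes near $Z$. Moreover,
$$\operatorname{supp}\chi_\varepsilon\cap\{\varphi\le0\}\subset\{\rho\ge2\delta\}\setminus Z\subset V .$$

The empty set is a solution on $V\cap\{\varphi>0\}$. Lemma 4.1 extends it uniquely to $V\cap(\{\varphi>0\}\cup\{\chi_\varepsilon>0\})$. As $\varepsilon\downarrow0$ these sets increase, and their union contains $\{\rho>2\delta\}\setminus Z$. We obtain a solution $T_\delta$ on $\{\rho>2\delta\}\setminus Z$ whose support is relatively compact in $X$.

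Such a solution is unique. Otherwise there is a cycle on $\{\rho>2\delta\}\setminus Z$ with nonempty relatively compact support $W$. The set $\overline W\setminus W$ lies in $Z\cup\{\rho=2\delta\}$. So for small $\varepsilon>0$, the function $\rho+\varepsilon\log|g|^2$ attains its maximum over $\overline W$ at a point of $W$. This contradicts the maximum principle.

The solutions $T_\delta$ therefore glue to the required $T$. ∎

## 5. The singular points are isolated

Let $\mathcal F$ be a foliation of a complex manifold $Y$ of dimension $N$. Call a closed set $A\subset Y$ *saturated* if $A\setminus\operatorname{Sing}\mathcal F$ is a union of leaves and is dense in $A$.

The first lemma is a special case of a theorem of Grauert and Remmert on thin boundary sets. We give a direct proof.

**Lemma 5.1.** *The complement of a saturated set $A$ is locally pseudoconvex.*

*Proof.* Work in a coordinate ball. By the Hartogs criterion, it suffices to consider a biholomorphically embedded closed polydisc $\bar\Delta^{N-1}_z\times\bar\Delta_w$ such that $A$ misses $\{z=0\}\cup\{|w|=1\}$, and to show that $A$ misses its interior.

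Otherwise the interior contains a point $(z^0,w^0)\in A\setminus\operatorname{Sing}\mathcal F$. Choose a holomorphic function $g$ that vanishes on $\operatorname{Sing}\mathcal F$ but not at this point. Consider the bidisc
$$\Sigma=\{(tz^0/\|z^0\|_\infty,\ w):\ |t|\le1,\ |w|\le1\}.$$
On the compact set $A\cap\Sigma$ we have $t\ne0$ and $|w|<1$. For $k$ large and then $\varepsilon$ small, the function
$$|g|\,|t|^{-k}+\varepsilon(|t|^2+|w|^2)$$
attains its maximum over $A\cap\Sigma$ at a point with $|t|<1$ and $g\ne0$. The plaque through that point lies in $A$ and meets $\Sigma$ in positive dimension. This contradicts the maximum principle. ∎

**Lemma 5.2.** *Let $A$ be saturated, and let $W\subset Y$ be an analytic set of pure dimension at least two. Then a smooth strictly psh function $\rho$ cannot attain a maximum on $A\cap W$.*

*Proof.* Suppose that the maximum is attained at $p$. On a small closed coordinate ball $\bar B$ centred at $p$,
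$$\rho\ge\rho(p)+\operatorname{Re}q+c|z|^2,$$
where $c>0$ and $q$ is a holomorphic polynomial vanishing at $p$. After a small quadratic perturbation, $q$ is nonconstant on a branch of $W$ at $p$. So there are points $p_k\to p$ of $W$ with $q(p_k)>0$.

The analytic sets $W\cap\{q=q(p_k)\}\cap\bar B$ have positive dimension and miss $A$. Their boundaries lie in one compact set disjoint from $A$. By Lemma 5.1, $-\log\operatorname{dist}(\cdot,A)$ is psh off $A$ near $\bar B$, if $B$ is small. The maximum principle bounds $\operatorname{dist}(p_k,A)$ from below, contradicting $p_k\to p\in A$. ∎

**Lemma 5.3.** *Let $A$ be saturated, and let $p\in A\cap\operatorname{Sing}\mathcal F$. If $\operatorname{Sing}\mathcal F$ has codimension at least three at $p$, then $A$ contains a neighbourhood of $p$ in $\operatorname{Sing}\mathcal F$.*

*Proof.* Malgrange's theorem [Ma] says that an integrable holomorphic $1$-form whose zero set has codimension at least three is locally a unit times $df$. Normalize $f(p)=0$. Near $p$, the set $\operatorname{Sing}\mathcal F=\{df=0\}$ lies in $\{f=0\}$. This hypersurface is nonsingular in codimension one, hence normal and locally irreducible. Choose a small ball $B$ in which $\{f=0\}\setminus\operatorname{Sing}\mathcal F$ is connected.

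Take points $x_k\to p$ in $A\setminus\operatorname{Sing}\mathcal F$. The irreducible component $W_k$ of $\{f=f(x_k)\}\cap B$ through $x_k$ lies in $A$.

Choose a complex $2$-plane $\Pi$ through $p$, and a sphere in $B$ centred at $p$ on which $\Pi$ misses $\operatorname{Sing}\mathcal F$. The plane through $x_k$ parallel to $\Pi$ meets $W_k$ in positive dimension, so this intersection reaches the sphere. Passing to a limit gives a point of $A\cap\{f=0\}$ outside $\operatorname{Sing}\mathcal F$. Therefore $\{f=0\}\cap B\subset A$. ∎

In dimension three we need one more argument.

**Lemma 5.4.** *Let $\dim Y=3$, let $A$ be saturated, and let $C\subset\operatorname{Sing}\mathcal F$ be an irreducible curve. Then the boundary $\partial_C(A\cap C)$ of $A\cap C$ in $C$ is discrete.*

*Proof.* Near a smooth point of $C$, choose coordinates with $C=\{x=y=0\}$ and a defining form
$$\omega=a\,dx+b\,dy+c\,dz .$$
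Call the replacement of $z$ by $z-\lambda_1x-\lambda_2y$ a *tilt*. It replaces $(a,b)$ by $(a+\lambda_1c,\ b+\lambda_2c)$. By Sard's theorem for $(a/c,b/c)$ on $\{c\ne0\}$, the set $\{a=b=0\}$ is a curve after a generic tilt. Then, at a generic point of $C$, the restriction of $\omega$ to the slice $z=\text{const}$ has an isolated zero.

Let $\mu(\mathcal F,C)<\infty$ be the least Milnor number $\dim\mathbb C\{x,y\}/(a,b)$ of a slice, over all smooth points of $C$ and all such coordinates. By upper semicontinuity, the minimum persists under small tilts and small moves along $C$. We argue by induction on $\mu$.

After blowing up points we may assume that $C$ is smooth. This affects only a discrete subset of $C$. Let $\sigma:Y'\to Y$ be the blow-up of $C$. Its exceptional divisor $D$ has fibres $D_p\cong\mathbb P^1$ over $p\in C$. Let $\mathcal F'$ be the transformed foliation, and let $A'$ be the closure of $\sigma^{-1}(A\setminus C)$. Then $A'$ is saturated and $\sigma(A')=A$.

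*Step 1: if $p\in\partial_C(A\cap C)$, then $D_p\subset A'$.*

Otherwise trivialize $D$ as $\Delta\times\mathbb P^1$ near $D_p$, so that $A'$ misses $\Delta\times\{R\le|s|\le\infty\}$. The set $A'$ also misses all fibres over the nonempty open set $\Delta\setminus A$. By Lemma 5.1, $(\Delta\times\mathbb C)\setminus A'$ is pseudoconvex. It contains a Hartogs figure whose envelope is $\Delta\times\mathbb C$. So $A'\cap D_p=\emptyset$, contradicting $p\in A$.

Call $D$ *vertical* if it is not $\mathcal F'$-invariant but its fibres are tangent to $\mathcal F'$.

*Step 2: the case where $D$ is not vertical.*

For $p$ outside a discrete set, $D_p$ contains a regular point of $\mathcal F'$ whose plaque either lies in $D$ or meets $D$ in a curve transverse to $D_p$. In both cases the part of the plaque in $D$ projects onto a neighbourhood of $p$ in $C$. By Step 1, such a point $p$ cannot lie in $\partial_C(A\cap C)$. This proves the lemma in this case.

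Assume from now on that $D$ is vertical.

*Step 3: some irreducible curve $\Gamma\subset D\cap\operatorname{Sing}\mathcal F'$ maps onto $C$.*

Otherwise a generic fibre $D_p$ lies in a leaf of $\mathcal F'$. Since $D_p$ is simply connected, a local submersive first integral continues to a neighbourhood of $D_p$. It descends to a holomorphic first integral $f$ of $\mathcal F$ near $p$. Since $D$ is not invariant, $f|_C$ is nonconstant. So $df\ne0$ at some points of $C$, and $\mathcal F$ is regular there. This is a contradiction.

*Step 4: $\mu(\mathcal F',\Gamma)<\mu(\mathcal F,C)$.*

In the chart $y=xs$,
$$\sigma^*\omega=c\,dz+(a+sb)\,dx+xb\,ds .$$
Let $\nu$ be the order of vanishing of this form along $D$. Verticality says that $c$ has order exactly $\nu$ and that $xb$ has larger order. Using the other chart as well, we get
$$1\le\nu=\operatorname{ord}_Cc\le\min(\operatorname{ord}_Ca,\operatorname{ord}_Cb).$$

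We exclude $\nu=1$ by Kupka's argument. If $\nu=1$, then $i_{\partial_z}d\omega=-dc\neq0$ at a generic point of $C$. Write $d\omega=i_\xi(dx\wedge dy\wedge dz)$, so that $\xi\ne0$ there. Integrability gives $\omega(\xi)=0$. Also $i_\xi d\omega=0$, so the flow of $\xi$ preserves $\omega$ and its zero set. Thus $\xi$ is tangent to $C$, which contradicts $i_{\partial_z}d\omega\neq0$. Hence $\nu\ge2$.

Take a slice that realizes $\mu(\mathcal F,C)$ at a generic point of $C$. After a small generic tilt, $xa+yb$ has order exactly $\nu+1$ on the slice. So the restricted form has multiplicity $\nu$ and is nondicritical. Its strict transform is the restriction of $x^{-\nu}\sigma^*\omega$, which defines $\mathcal F'$.

For a nondicritical plane singularity of multiplicity $\nu$, the blow-up formula [MM] is
$$\mu=\nu^2-\nu-1+\sum_q\mu_q,$$
where the $\mu_q$ are the Milnor numbers of the strict transform along the exceptional line. The blown-up slice is transverse to $\Gamma$, and $\nu^2-\nu-1>0$. This proves Step 4.

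By induction, $\partial_\Gamma(A'\cap\Gamma)$ is discrete. The map $\Gamma\to C$ is finite and open, and $A'$ has no points over $C\setminus A$. So by Step 1, every point of $\Gamma$ over $\partial_C(A\cap C)$ belongs to $\partial_\Gamma(A'\cap\Gamma)$. Hence $\partial_C(A\cap C)$ is discrete. ∎

## 6. End of the proof of Theorem A

Let $T$ be the solution from Proposition 4.2. Let $A$ be the closure of $e(T)$ in $X'$, and put $K=A\cap Z$.

Away from $M$ the solution $T$ is a cycle. So $A$ is saturated in the neighbourhood $X'\setminus M$ of $Z\cap X'$. The sets $A\cap\{\rho\ge\delta\}$ are compact. Thus $\rho$ attains a maximum on every nonempty closed subset of $A$. In particular, $A$ contains no positive-dimensional closed analytic subset of $X'$.

**The set $K$ is discrete.** Suppose first that $N\ge4$. By Lemma 5.2, $A$ meets no irreducible component of $Z\cap X'$ of dimension at least two. Hence $Z$ has codimension at least three at each point of $K$. By Lemma 5.3, $K$ is open and closed in $Z\cap X'$. So $K$ is analytic, and therefore consists of isolated points of $Z$.

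Now let $N=3$, and let $C$ be an irreducible curve in $Z\cap X'$. The complement of a discrete set in $C$ is connected. By Lemma 5.4, $A\cap C$ is therefore discrete or equal to $C$. The second alternative has been excluded, so $K$ is discrete.

**Isolated points of $Z$.** Let $p\in K$ be isolated in $Z$. By Malgrange's theorem, $\mathcal F$ has a first integral $f$ with an isolated critical point at $p$ and $f(p)=0$. On a Milnor tube with $p$ removed, $f$ is a submersion onto a disc with connected fibres [Mi].

By $(*)$, $T$ is given on this punctured tube by a locally finite family of arcs in the disc. After shrinking the disc, these are finitely many arcs $\{\operatorname{Im}h_i=0\}$ through $0$, with each $h_i$ biholomorphic. So there $T$ is the disjoint union of the sheets
$$\{\operatorname{Im}(h_i\circ f)=0\}\setminus\{p\}.$$
Add one point over $p$ to each sheet. These are standard singular points.

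**The remaining points.** These occur only if $N=3$. Over each remaining $p\in K$, add one point to $T$. Its punctured neighbourhoods are the preimages in $T$ of the punctured neighbourhoods of $p$.

We show that $A$ contains no germ of a complex surface $\Sigma$ at such a point $p$. Suppose that it does, and let $f$ be a reduced equation of $\Sigma$. Since $K$ is discrete, $\Sigma\cap Z=\{p\}$. Off $p$, the surface lies locally in finitely many sheets $\tau^{-1}(\gamma_i)$. By the open mapping theorem it is locally a plaque. So $\Sigma$ has at most an isolated singularity, and is normal.

Let $\omega$ define $\mathcal F$ at $p$. At the points of $\Sigma\setminus\{p\}$ we have $\omega=u\,df$, with $u$ holomorphic and nonvanishing. By normality, $u$ extends to a unit at $p$. Dividing by it, we get
$$\omega=df+f\eta$$
with a holomorphic $1$-form $\eta$.

Parametrize a branch of $Z$ at $p$ by $\gamma(t)$. Then $f\circ\gamma\not\equiv0$, $f(\gamma(0))=0$, and $(f\circ\gamma)'=-(f\circ\gamma)\,\eta(\gamma')$. Comparing orders of vanishing gives a contradiction.

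**The filling.** Let $H$ be $T$ together with the added points, and let $\iota=\pi\circ e$, extended continuously. The map $H\to A$ is proper. The sets $A\cap\{\rho\geq\delta\}$ are compact, and $\{\rho\le1\}$ is bounded in $\mathbb C^N$. So $\iota:H\to\mathbb C^N\setminus\widehat S$ is proper with bounded image.

Conditions 1–3 of the definition hold because $T$ is a region of $\mathcal G$ bounded by the lift of $M\setminus\widehat S$. Together with §3, this proves Theorem A. ∎

**Remark.** The exceptional set hides no additional boundary: *$\overline{\iota(H)}$ meets every loop that has odd linking number with $M$.*

Indeed, the complement of a polynomially convex compact set in $\mathbb C^N$, $N\geq3$, is simply connected [Fo]. A loop disjoint from $\overline{\iota(H)}$ can be moved slightly off the pluripolar set $\widehat S$. It then bounds a disc that avoids $\widehat S$ and the singular points, and is transverse to $\iota$ and to $M$. The fibre product of this disc with $H$ is a compact $1$-manifold. Its boundary points are the intersections of the disc with $M$, so their number is even.

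## 7. Examples

**1. Dense orbits.** Put $x_j=\log|z_j|$, and let $\lambda\in\mathbb R^N$ not be a multiple of a rational vector. Then
$$M=\{z\in(\mathbb C^*)^N:\ \lambda\cdot x=0,\ |x|=1\}\cong S^{N-2}\times(S^1)^N$$
is nowhere minimal and has no complex points. Its orbits are the leaves of $\sum\lambda_j\,d\arg z_j=0$, and each is dense in $M$. The filling is $\{\lambda\cdot x=0,\ |x|\le1\}$. It cannot be obtained by filling compact orbits.

**2. Singular points occur.** The manifold $M=\{\operatorname{Im}\sum z_j^2=0,\ |z|=1\}$ is flat everywhere. Its filling is the cone $\{\operatorname{Im}\sum z_j^2=0,\ |z|\le1\}$, which has a standard singular point at $0$.

**3. The hull $\widehat S$ is needed.** Let $M$ be the image of the unit sphere of $\mathbb C^{N-1}\times\mathbb R$ under
$$(z,s)\mapsto\big(z,\ (s-\tfrac12)^2+i(s-\tfrac12)^3\big);$$
compare the examples in [LNR1]. This map embeds the sphere, and $S=\{|z|^2=\tfrac34,\ w=0\}$. The filling is the image of the ball. It has a cuspidal edge exactly along $\widehat S=\{|z|^2\le\tfrac34,\ w=0\}$.

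**4. Dimension three.** Suppose that $\mathbb{CP}^2$ contains a compact nonsingular real-analytic Levi-flat hypersurface; see [Sh] for this open problem. The cone over it meets $S^5$ in an everywhere flat $M$. The filling of $M$ is the part of the cone in the unit ball. A holomorphic first integral at the vertex would be constant on each complex line of the cone, hence constant. So the vertex would be a nonstandard singular point.
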